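\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\RR{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}

\begin{document}
\title{Alon's Conjecture on Universal Random Permutations: A Scan Statistic Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A permutation is $k$-universal if it contains every pattern of length $k$. Alon conjectured in 1999 that a random permutation of length $(1/4+\epsilon)k^2$ is $k$-universal with high probability, and He and Kwan proved that length $2000k^2\log\log k$ suffices. In this paper, we show that the conjectured order is right and the conjectured constant is wrong. Length $(1+o(1))k^2$ suffices, but for some absolute $c>0$, a random permutation of length $(1/4+c)k^2$ misses an explicit layered pattern except with exponentially small probability. Both proofs treat the search for a pattern as a scan over thresholds, and control the scan through a sparse set of reference thresholds.
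\end{abstract}

\section{Introduction}

\IEEEPARstart{P}{attern} containment is the basic notion of substructure for permutations. A permutation $\sigma$ {\it contains} a permutation $\pi$ of $[k]=\{1,\ldots,k\}$ if some $k$ entries of $\sigma$ are in the same relative order as the entries of $\pi$. It is {\it $k$-universal} if it contains all $k!$ such patterns. Counting shows that a $k$-universal permutation has length at least $k^2/e^2$ \cite{arratia}, a bound slightly improved in \cite{cks}, and explicit constructions have length about $k^2/2$ \cite{miller,ev}. Our interest is in how large $n$ must be for a uniformly random permutation $\sigma_n$ of $[n]$ to be $k$-universal.

The most familiar obstruction is the monotone pattern. The longest increasing subsequence of $\sigma_n$ has length $(2+o(1))\sqrt n$ \cite{ls,vk}, so $n$ must be at least $(1/4-o(1))k^2$. Alon conjectured that this is also enough: for every fixed $\epsilon>0$, if $n\ge(1/4+\epsilon)k^2$, then $\sigma_n$ is $k$-universal with probability tending to one \cite{arratia,hk}.

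The conjecture makes two assertions. The first is that no single pattern is harder to find than the monotone one. A greedy search finds any one given pattern when $n=(1+o(1))k^2$, and optimal online searches for one pattern were recently studied in \cite{adt}. B\'ona \cite{bona} showed that layered patterns of a fixed length are at least as easy to avoid as monotone ones in the sense of exponential growth rates, but that result concerns $n$ far above the threshold. The second assertion is that finding all patterns at once costs no more than finding the hardest. A union bound over patterns gives only $n=O(k^2\log k)$. The best bound we know of is $n=2000k^2\log\log k$, due to He and Kwan \cite{hk}, who run many shifted greedy searches and split each pattern into a structured and a quasirandom part.

Our approach to both assertions has a parallel in colocalization analysis. Wang, Arena, Eliceiri and Yuan \cite{waey} evaluate a rank statistic on the observations lying above a pair of thresholds, and then optimize over the thresholds. They show that this scan gains very little on independent data. Their proof projects each pair of thresholds onto a sparse reference set, bounds the resulting change in the statistic, and takes a union bound over the reference set alone; approximating sets of this kind also appear in \cite{adh,walther}. Embedding a layered pattern is a scan of the same type, because each layer must lie above the two thresholds set by the previous one. We find that for long decreasing layers, the scan gains too little to recover the lower-order cost of each layer. These costs then add up and change the leading constant.

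In this paper, we first define the statistic and explain why decreasing layers behave differently from increasing ones. We then disprove the conjecture, and determine the first-order correction to the constant $1/4$ for long layers. Finally, we show that $(1+o(1))k^2$ entries suffice for universality, which removes the factor $\log\log k$ from \cite{hk}. The proofs are given in the appendices.

\section{Quantifying the Cost of a Layer}
\label{sc:cost}

Let $\Pi$ be a Poisson process of unit intensity on $\RR^2$. Read from left to right, the points of $\Pi$ in a rectangle define a permutation, which is uniform given the number of points. A {\it chain} is a set of points whose second coordinates are monotone in the first, and an {\it $\ell$-layer} is a decreasing chain of $\ell$ points. Our counterexample is the permutation
$$
\pi_{\ell,m}=(\ell,\ldots,1,\ \ 2\ell,\ldots,\ell+1,\ \ \ldots,\ \ m\ell,\ldots,(m-1)\ell+1).
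$$
A copy of it consists of $m$ such layers, each above and to the right of the one before.

For a pair of thresholds $z\in\RR^2$ and for $a,b>0$, write $Q(z;a,b)=z+(0,a]\times(0,b]$. We measure the cost of placing one layer above $z$ by
$$
T_\ell(z):=\min\{a+b:\ Q(z;a,b)\text{ contains an $\ell$-layer of }\Pi\},
$$
and put $T_\ell=T_\ell(0)$. The constant $1/4$ corresponds to a cost of $\ell$ per layer, since a square of side $k/2$ has width plus height equal to $k$. We shall see that in fact $\EE T_\ell=\ell+(\kappa+o(1))\ell^{1/3}$ with $\kappa>0$.

This alone proves nothing, because an embedding may pay more for one layer in order to reach a better threshold for the next. We therefore consider the scan statistic
\begin{equation}
\label{eq:scan}
U_d:=\inf\left\{a+b:\ |t|\le w,\ |a-b|\ge d,\ Q((t,-t);a,b)\text{ contains an $\ell$-layer}\right\},
\end{equation}
where $w,d\ge0$ are integers and the dependence on $\ell$ and $w$ is suppressed. Thus $U_0$ is the least cost over a whole segment of thresholds. The variables $U_d$ with large $d$ account for unbalanced rectangles, which an embedding needs in order to move quickly from one segment to another.

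The main observation is that the whole segment can be projected onto the single reference threshold $z^\ast=(-2w,-2w)$. Given a layer in $Q((t,-t);a,b)$, attach a square of side $2w+t$ at the upper left corner of this rectangle, and a square of side $2w-t$ at its lower right corner. Decreasing chains in the two squares extend the layer, and the result lies in $Q(z^\ast;a+4w,b+4w)$ for every $t$. The cost rises by exactly $8w$, and the number of points rises by $8w$ up to an error of order roughly $w^{1/3}$. We shall take $w\approx\ell^{3/4}$. The error is then negligible next to $\ell^{1/3}$, while the segment is so long that an efficient embedding rarely leaves it.

{\it Remark:} If increasing chains are used in place of layers, the law of $T_\ell$ does not change, as the proof of Lemma~\ref{lm:single} shows. The projection, however, breaks down. An increasing chain must be extended through the rectangle between $z^\ast$ and $(t,-t)$, which is in general far from square. The two patterns thus have the same cost at a fixed threshold, and differ only in what a scan can gain.

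\section{The Universality Threshold}

\subsection{Failure of the Conjectured Constant}

Let $\chi$ have the Tracy--Widom GOE distribution \cite{tw}, and set
$$
\xi:=-\chi/2,\qquad \kappa:=\EE\xi.
$$
Numerically $\kappa\approx0.60$. We need only that $\kappa>0$, and we prove this in Lemma~\ref{lm:single}.

\begin{theorem}
\label{thm:lower}
Let $0<\kappa_1<\kappa<\kappa_2$. For every sufficiently large fixed $\ell$, there is $q<1$ such that the following hold with $k=m\ell$.
\begin{enumerate}
\item[(i)] If $n\le (1+\kappa_1\ell^{-2/3})^2k^2/4$, then $\PP(\sigma_n\text{ contains }\pi_{\ell,m})\le 2q^m$.
\item[(ii)] If $n\ge (1+\kappa_2\ell^{-2/3})^2k^2/4$, then $\PP(\sigma_n\text{ contains }\pi_{\ell,m})\to1$ as $m\to\infty$.
\end{enumerate}
In particular, there is an absolute constant $c>0$ such that, for all sufficiently large integers $k$ and all $n\le(1/4+c)k^2$,
$$
\PP(\sigma_n\text{ is $k$-universal})\le e^{-ck}.
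$$
\end{theorem}

The last statement follows from (i) by fixing $\kappa_1$ and $\ell$, because a $k$-universal permutation contains $\pi_{\ell,\lfloor k/\ell\rfloor}$. Alon's conjecture is therefore false, and it fails already for a single pattern. Part (ii) shows that, for long layers, placing the layers greedily is optimal up to $o(\ell^{1/3})$ per layer.

\subsection{Embedding Every Pattern}

The conjectured order of magnitude is nevertheless correct.

\begin{theorem}
\label{thm:upper}
There is an absolute constant $C$ such that, if $n\ge k^2+Ck^{15/8}\log k$, then $\sigma_n$ is $k$-universal with probability tending to one as $k\to\infty$.
\end{theorem}

The embedding is found by the shifted greedy search of He and Kwan \cite{hk}, given in Algorithm~\ref{ag:embed}. Here {\it strip $r$} is the set $\RR\times(r-1,r]$.

\begin{algorithm}
\caption{shifted greedy embedding}
\label{ag:embed}
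\begin{algorithmic}
\REQUIRE points $\Pi$, pattern $\pi$, number of shifts $S$, width $W$
\ENSURE a copy of $\pi$ in $(0,W]\times(0,k+S]$, or failure
\FOR{$t=1$ to $S$}
\STATE $x_0\leftarrow0$
\FOR{$i=1$ to $k$}
\STATE $(x_i,y_i)\leftarrow$ the leftmost point of $\Pi$ in strip $\pi(i)+t$ with $x_i>x_{i-1}$
\ENDFOR
\STATE {\bf if} $x_k\le W$ {\bf then return} $(x_i,y_i)_{i=1}^k$
\ENDFOR
\RETURN failure
\end{algorithmic}
\end{algorithm}

What is new is the analysis. We cut $\pi$ into short words and, for each word and shift, scan over all thresholds at which the search might start. After this scan, the performance of a shift on a word no longer depends on the rest of $\pi$. A union bound over short words can then replace the union bound over all $k!$ patterns. It shows that each word is slow for only a few shifts, and averaging gives one shift that is fast on almost every word of $\pi$.

\section{Concluding Remarks}

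We have shown that the length at which a random permutation becomes $k$-universal lies between $(1/4+c)k^2$ and $(1+o(1))k^2$. In the lower bound, a scan over thresholds is too weak to speed up the embedding of a layered pattern. In the upper bound, a scan over starting points is too weak to slow down the greedy search.

We have not determined the true constant, or shown that it exists, and our argument gives no useful numerical value of $c$. A natural replacement for Alon's conjecture is that the universality threshold is asymptotic to the largest threshold of a single pattern. This remains open, as does the question of which patterns are hardest.

\appendices
\section{Proof of Theorem~\ref{thm:lower}}

We list the published results that we use, and then proceed from one threshold, to one segment of thresholds, to a whole embedding. The lemmas are proved in Appendix~\ref{sc:lemmas}. The letters $c$ and $C$ denote positive absolute constants whose values may change from line to line.

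\paragraph{Known results} Let $L(A)$ be the length of the longest increasing chain of $\Pi$ in a rectangle of area $A$. Its law depends only on $A$, and the longest decreasing chain has the same law. Put $\psi(\theta)=2\sinh(\theta/2)$, so that $\psi(\theta)\le\theta+\theta^3$ for $0\le\theta\le1$.

\begin{enumerate}
\item[(F1)] (Backelin, West and Xin \cite{bwx}; see also \cite{kratt}.) A transversal of a Ferrers board is a set of cells with exactly one in each row and column. It contains a pattern of length $\ell$ if $\ell$ of its cells form that pattern and the smallest rectangle containing them lies in the board. On every board, equally many transversals contain $12\cdots\ell$ and $\ell\cdots21$.

\item[(F2)] (Baik and Rains \cite{br}.) Let $H(v)$ be the length of the longest increasing chain of $\Pi$ in the triangle $\{x,y>0,\ x+y\le v\}$. Then $2(H(v)-v)/v^{1/3}$ converges in law to $\chi$ as $v\to\infty$. The law of $\chi$ is continuous and has finite variance.

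\item[(F3)] (Sepp\"al\"ainen \cite{sep}.) For $x\ge2$, as $r\to\infty$,
$$
-r^{-1}\log\PP(L(r^2)\ge xr)\to 2x\cosh^{-1}(x/2)-2\sqrt{x^2-4}=\sup_{\theta\ge0}\{\theta x-2\psi(\theta)\}.
$$

\item[(F4)] (A weak form of the lower tail estimates of Baik, Deift and Johansson \cite[Lemma 7.1]{bdj}; see also \cite{lmr}.) For $r\ge1$ and $x\ge0$, we have $\PP(L(r^2)\le 2r-xr^{1/3})\le Ce^{-cx}$.
\end{enumerate}

Placing $j$ squares along a diagonal shows that $\PP(L(A)\ge\ell)^j\le\PP(L(j^2A)\ge j\ell)$. Letting $j\to\infty$ and using (F3), we get
\begin{equation}
\label{eq:uppertail}
\PP(L(A)\ge\ell)\le\exp\{-\theta\ell+2\sqrt A\,\psi(\theta)\}\qquad\text{for all }A,\theta>0.
\end{equation}
When $\ell<2\sqrt A$ this bound is trivial, since $\psi(\theta)\ge\theta$.

For $z=(x,y)$, call $s(z)=x+y$ the {\it level} of $z$, and write $\delta(z)=x-y$. We shall reveal $\Pi$ in order of increasing level. By the strong Markov property, the points above a finite stopping level form a Poisson process independent of what has been revealed.

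\paragraph{A single threshold} We start with a crude bound on the scan, which loses a polynomial factor, and a precise description of one threshold.

\begin{lemma}
\label{lm:crude}
For all integers $\ell\ge1$ and $w,d\ge0$, and all reals $v\ge d$ and $\theta>0$,
$$
\PP(U_d<v)\le(2w+1)^2(v+2)^2\exp\left\{-\theta\ell+\psi(\theta)\sqrt{(v+4)^2-d^2}\right\}.
$$
\end{lemma}

\begin{lemma}
\label{lm:single}
Let $X_\ell=(T_\ell-\ell)/\ell^{1/3}$. Then $X_\ell$ converges in law to $\xi$, and $\EE X_\ell\to\kappa>0$. Moreover, $\PP(X_\ell\le-x)\le e^{1-x}$ for all $\ell\ge1$ and $x\ge0$.
\end{lemma}

\paragraph{A segment of thresholds} From now on, $\ell$ is large and
\begin{equation}
\label{eq:param}
\rho=\ell^{-1/3},\quad B=\lfloor\ell^{1/20}\rfloor,\quad D=\lceil\ell^{7/10}\rceil,\quad w=BD+1,\quad h=\lceil\ell^{3/10}\rceil.
\end{equation}
Thus $w\sim\ell^{3/4}$. Fix $\lambda\in(0,1/4]$, independently of $\ell$, and write
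$$
Y_d=\rho(U_d-\ell),\qquad \phi_d=\EE e^{-\lambda Y_d}.
$$
The aim of this step is to prove that
\begin{equation}
\label{eq:onestep}
\limsup_{\ell\to\infty}\Big(\phi_0+2\sum_{d\ge D}\phi_d\Big)\le\EE e^{-\lambda\xi}.
\end{equation}

Let $d\in\{0,D\}$ and $g_d=\rho d^2/(5\ell)$. For $d\le v\le2\ell$,
$$
\sqrt{(v+4)^2-d^2}\le v+4-{d^2\over5\ell}\le3\ell.
$$
Lemma~\ref{lm:crude} with $\theta=\rho$ therefore gives
$$
\PP(U_d<v)\le C\ell^4\exp\{\rho(v-\ell)-g_d\}.
$$
This also holds for $v<d$, since $U_d\ge d$. For $x\ge0$, we may take $v=\ell+(g_d-x)/\rho\le2\ell$ to obtain $\PP(Y_d-g_d<-x)\le C\ell^4e^{-x}$. Integrating,
\begin{equation}
\label{eq:mgf}
\EE e^{-\mu Y_d}\le C\ell^4e^{-\mu g_d},\qquad 0<\mu\le1/2,\quad d\in\{0,D\}.
\end{equation}

We can now dispose of the unbalanced rectangles. The variable $U_d$ is nondecreasing in $d$, and $U_d-\ell\ge d/2$ when $d>2\ell$. Since $g_D\ge\ell^{1/15}/5$,
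\begin{equation}
\label{eq:big}
\sum_{d\ge D}\phi_d\le C\ell^5e^{-\lambda\ell^{1/15}/5}+\sum_{d>2\ell}e^{-\lambda\rho d/2}\to0.
\end{equation}

For $\phi_0$ no polynomial loss is affordable, and we use the projection of Section~\ref{sc:cost}.

\begin{lemma}
\label{lm:proj}
With the parameters in \eqref{eq:param}, let $z^\ast=(-2w,-2w)$ and $\ell'=\ell+8w-2h$. For large $\ell$, there is an event $G$ with $\PP(G^c)\le C\ell^3\exp(-c\ell^{1/20})$ such that, on $G\cap\{U_0<2\ell\}$,
$$
U_0-\ell\ge T_{\ell'}(z^\ast)-\ell'-2h.
$$
\end{lemma}

Split the expectation defining $\phi_0$ over the events $G\cap\{U_0<2\ell\}$, $G\cap\{U_0\ge2\ell\}$ and $G^c$. On the last of these, apply the Cauchy--Schwarz inequality and \eqref{eq:mgf} with $\mu=2\lambda$. This gives
$$
\phi_0\le e^{2\lambda\rho h}\,\EE\exp\{-\lambda(\ell'/\ell)^{1/3}X_{\ell'}\}+e^{-\lambda\ell^{2/3}}+\{C\ell^4\PP(G^c)\}^{1/2}.
$$
The last two terms tend to zero. Also $\rho h\to0$ and $\ell'/\ell\to1$. By Lemma~\ref{lm:single}, the variables inside the remaining expectation converge in law to $e^{-\lambda\xi}$ and have bounded second moments. Hence $\limsup\phi_0\le\EE e^{-\lambda\xi}$. Together with \eqref{eq:big}, this proves \eqref{eq:onestep}.

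\paragraph{The approximating set for an embedding} Suppose that $(0,N]^2$ contains a copy of $\pi_{\ell,m}$. Let $z_0=0$, and let $z_j$ be the coordinatewise maximum of the $j$th layer. Write $z_j-z_{j-1}=(a_j,b_j)$. Then $Q(z_{j-1};a_j,b_j)$ contains an $\ell$-layer, and $s(z_m)\le2N$.

We assign to this copy a {\it code} $(d_j,e_j)_{j=1}^m$. Put $d_j=0$ if $|a_j-b_j|<D$, and otherwise let $d_j$ be $a_j-b_j$ rounded toward zero. In both cases,
$$
|a_j-b_j|\ge|d_j|\qquad{\rm and}\qquad|a_j-b_j-d_j|<D.
$$
Set $A_0=0$ and $A_j=A_{j-1}+d_j+e_j$. Here $e_j=0$ unless $B$ divides $j$, in which case $e_j$ is the integer that makes $A_j=\lfloor\delta(z_j)\rfloor$. The discrepancy $|\delta(z_j)-A_j|$ is less than one at multiples of $B$, and before correction it grows by less than $D$ per step. Therefore
$$
|\delta(z_j)-A_j|\le w\qquad{\rm and}\qquad|e_j|\le w\qquad\text{for all }j.
$$
So every code has $d_j=0$ or $|d_j|\ge D$ for each $j$, and there are at most $(2w+1)^{m/B}$ choices of $(e_j)_{j=1}^m$.

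Now fix a deterministic code of this form, which also fixes $A_0,\ldots,A_m$. Define levels $0=s_0<s_1<\cdots<s_m$ recursively. Let $s_j-s_{j-1}$ be the infimum of $a+b$ over all rectangles $Q(z;a,b)$ that contain an $\ell$-layer and satisfy
\begin{equation}
\label{eq:admissible}
s(z)=s_{j-1},\qquad|\delta(z)-A_{j-1}|\le2w,\qquad|a-b|\ge|d_j|.
\end{equation}
Such a rectangle lies between the levels $s_{j-1}$ and $s_{j-1}+a+b$. Hence each $s_j$ is an almost surely finite stopping level for the right-continuous filtration. The thresholds $z$ allowed by \eqref{eq:admissible} form a translate of the segment in \eqref{eq:scan}. By the strong Markov property, the increments $s_j-s_{j-1}$ are independent, and the $j$th has the law of $U_{|d_j|}$.

We claim that if some copy has this code, then $s_j\le s(z_j)$ for every $j$. This is clear for $j=0$. Assuming it for $j-1$, move $z_{j-1}$ in the direction $(-1,-1)$ to the point $z$ of level $s_{j-1}$. The rectangle from $z$ to $z_j$ still contains the $j$th layer. The move changes neither $\delta(z_{j-1})$ nor the difference between width and height, so this rectangle satisfies \eqref{eq:admissible}. Its width plus height is $s(z_j)-s_{j-1}$, which proves the claim. In particular, $s_m\le2N$.

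\paragraph{Nonexistence of a copy} Take $2N=m(\ell+\kappa_1\ell^{1/3})$. For a fixed code, Markov's inequality gives
$$
\PP(s_m\le2N)\le e^{\lambda\kappa_1m}\prod_{j=1}^m\phi_{|d_j|}.
$$
Summing over codes, the probability that $(0,N]^2$ contains $\pi_{\ell,m}$ is at most $q^m$, where
$$
q=e^{\lambda\kappa_1}(2w+1)^{1/B}\Big(\phi_0+2\sum_{d\ge D}\phi_d\Big).
$$
The function $\lambda\mapsto e^{\lambda\kappa_1}\EE e^{-\lambda\xi}$ is finite on $[0,1)$ by Lemma~\ref{lm:single}. It equals one at zero, where its right derivative is $\kappa_1-\kappa<0$. Choose $\lambda\in(0,1/4]$ at which it is less than one. Since $(2w+1)^{1/B}\to1$, inequality \eqref{eq:onestep} shows that $q<1$ for all large $\ell$.

The probability that $\sigma_n$ contains a given pattern is nondecreasing in $n$. If $n\le N^2=(1+\kappa_1\ell^{-2/3})^2k^2/4$, then the square contains at least $n$ points with probability at least $1/2$. Hence $\PP(\sigma_n\text{ contains }\pi_{\ell,m})\le2q^m$, which is (i).

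\paragraph{Existence of a copy} Choose $\kappa_3\in(\kappa,\kappa_2)$. By Lemma~\ref{lm:single}, $\EE T_\ell<\ell+\kappa_3\ell^{1/3}$ for large $\ell$. Put $z_0=0$, and let $z_j$ be the upper right corner of the almost surely unique rectangle attaining $T_\ell(z_{j-1})$. The strong Markov property shows that the vectors $z_j-z_{j-1}$ are independent and identically distributed. Reflection in the diagonal preserves layers, so both coordinates have mean $\EE T_\ell/2$.

By the law of large numbers, with probability tending to one these rectangles give a copy of $\pi_{\ell,m}$ in the square of side $(1+\kappa_3\ell^{-2/3})k/2$. For $n$ as in (ii), this square contains at most $n$ points with probability tending to one. Monotonicity in $n$ now gives (ii). \qed

\section{Proof of Theorem~\ref{thm:upper}}

Let $k$ be large, and set
$$
b=\lceil k^{1/4}\rceil,\qquad S=\lceil k^{7/8}\rceil,\qquad u=\sqrt b\,\log k.
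$$
The first coordinates of the points in different strips form independent Poisson processes of unit rate.

A {\it word} is a sequence $v=(v_1,\ldots,v_p)$ of distinct elements of $[k]$, with $1\le p\le b$. For a shift $t\in[S]$ and a starting threshold $x\ge0$, run the greedy search from $x$ through the strips $v_1+t,\ldots,v_p+t$. Let $F(v,t,x)$ be the first coordinate of the last point selected. This is nondecreasing in $x$. Call $t$ {\it slow} for $v$ if
$$
\max_{x\in\{0,1,\ldots,2k\}}\{F(v,t,x)-x\}>p+u.
$$
The integer grid controls the full scan. Indeed, if $t$ is not slow for $v$, then
\begin{equation}
\label{eq:fast}
F(v,t,x)\le F(v,t,\lceil x\rceil)\le x+p+u+1\qquad\text{for all real }x\in[0,2k].
\end{equation}

\paragraph{Two properties of the point set} The next lemma is the only probabilistic step, and it does not refer to the pattern.

\begin{lemma}
\label{lm:slow}
With probability tending to one, both of the following hold.
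\begin{enumerate}
\item[(a)] Every word has fewer than $b^3$ slow shifts.
\item[(b)] For every real $x\in[0,2k]$, each of the strips $1,\ldots,k+S$ has a point with first coordinate in $(x,x+4\log k]$.
\end{enumerate}
\end{lemma}

\paragraph{Choice of the shift} Assume (a) and (b), and let $\pi$ be any permutation of $[k]$. Cut the sequence $\pi(1),\ldots,\pi(k)$ into $J=\lceil k/b\rceil$ consecutive words. By (a) and averaging, some $t\in[S]$ is slow for at most $Jb^3/S$ of these words. Run the greedy search for $\pi$ with this shift, starting at zero, and put
$$
W=k+J(u+1)+{Jb^3\over S}\cdot4b\log k=k+O(k^{7/8}\log k).
$$
As long as the search is in $[0,2k]$, a word of length $p$ for which $t$ is not slow advances it by at most $p+u+1$, by \eqref{eq:fast}. Each letter of any other word advances it by at most $4\log k$, by (b). These allowances sum to at most $W$, and $W\le2k$ for large $k$. By induction, the search never passes $W$.

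It follows that the points in $(0,W]\times(0,k+S]$ contain every pattern of length $k$. Their number is Poisson with mean $W(k+S)=k^2+O(k^{15/8}\log k)$. For a suitable $C$, it is therefore at most $k^2+Ck^{15/8}\log k$ with probability tending to one. The theorem follows because $\PP(\sigma_n\text{ is $k$-universal})$ is nondecreasing in $n$. \qed

\section{Proofs of the Lemmas}
\label{sc:lemmas}

\begin{proof}[Proof of Lemma~\ref{lm:crude}]
If $U_d<v$, then some rectangle in \eqref{eq:scan} contains an $\ell$-layer and has $a+b<v$. Enlarge it to the smallest rectangle with integer vertices. The new lower left corner lies in $[-w,w]^2$, and the new sides are at most $a+2$ and $b+2$. There are at most $(2w+1)^2(v+2)^2$ rectangles that can arise in this way, and the area $A$ of each satisfies
$$
4A\le4(a+2)(b+2)=(a+b+4)^2-(a-b)^2\le(v+4)^2-d^2.
$$
The lemma follows from \eqref{eq:uppertail} and a union bound.
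\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:single}]
Fix $v>0$ and consider the points of $\Pi$ in the triangle $\{x,y>0,\ x+y\le v\}$. Condition on their sorted first coordinates $(x_i)$ and their sorted second coordinates $(y_j)$. The cells $(i,j)$ with $x_i+y_j\le v$ form a Ferrers board. Since the intensity is constant, the points form a uniformly random transversal of this board.

The transversal contains $\ell\cdots21$ in the sense of (F1) exactly when $T_\ell\le v$. It contains $12\cdots\ell$ exactly when $H(v)\ge\ell$. Hence
\begin{equation}
\label{eq:duality}
\PP(T_\ell\le v)=\PP(H(v)\ge\ell).
\end{equation}
Taking $v=\ell+x\ell^{1/3}$ and applying (F2), we get $\PP(X_\ell\le x)\to\PP(\chi\ge-2x)=\PP(\xi\le x)$.

By \eqref{eq:duality}, $T_\ell$ has the law of the lowest level at which an increasing chain of $\ell$ points in the positive quadrant can end. Starting afresh from that endpoint and using the strong Markov property gives the stochastic domination
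\begin{equation}
\label{eq:subadd}
T_{j\ell}\le_{\rm st}T_\ell^{(1)}+\cdots+T_\ell^{(j)},
\end{equation}
where the summands are independent copies of $T_\ell$. With $j=2$ and $\ell\to\infty$, this yields $2^{1/3}\xi\le_{\rm st}\xi+\xi'$, where $\xi'$ is an independent copy of $\xi$. Comparing means shows that $\kappa\ge0$. If $\kappa=0$, the two sides have equal means and hence equal laws. Then $2^{2/3}{\rm Var}(\xi)=2{\rm Var}(\xi)$, which is impossible because the variance is finite and positive. So $\kappa>0$.

For the lower tail, combine \eqref{eq:subadd} with Lemma~\ref{lm:crude}, applied with $w=d=0$ and layer length $j\ell$. For $v\ge0$,
$$
\PP(T_\ell\le v)^j\le\PP(T_{j\ell}<jv+1)\le(jv+3)^2\exp\{-\theta j\ell+\psi(\theta)(jv+5)\}.
$$
Taking $j$th roots and letting $j\to\infty$ gives $\PP(T_\ell\le v)\le\exp\{-\theta\ell+\psi(\theta)v\}$. With $\theta=\ell^{-1/3}$ and $v=\ell-x\ell^{1/3}$, the exponent is at most $-x+\theta^3v\le1-x$. If this $v$ is negative, the probability is zero.

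For the upper tail, let $v=\ell+x\ell^{1/3}$ with $x\ge1$, and consider a square of side $v/2$. By (F4),
$$
\PP(X_\ell>x)\le\PP(L(v^2/4)<\ell)\le C\exp\left\{-c\,{v-\ell\over v^{1/3}}\right\}\le C\exp\left\{-{cx\over(1+x)^{1/3}}\right\}.
$$
The two tail bounds make $(X_\ell)$ uniformly integrable, so $\EE X_\ell\to\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:proj}]
Let $G$ be the event that every square in $[-3\ell,3\ell]^2$ with integer vertices and side $r\in[w-2,3w]$ contains a decreasing chain of at least $2r-h+4$ points. There are at most $C\ell^3$ such squares, and $(h-4)/r^{1/3}\ge c\ell^{1/20}$ for each. The bound on $\PP(G^c)$ follows from (F4). Any square of real side $r$ contains a square with integer vertices and side at least $r-2$. So on $G$, every square in $[-3\ell,3\ell]^2$ of real side $r\in[w,3w]$ contains a decreasing chain of at least $2r-h$ points.

Assume that $G$ holds and that $Q=Q((t,-t);a,b)$ contains an $\ell$-layer, where $|t|\le w$ and $a+b<2\ell$. Consider the squares
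$$
Q_1=(-2w,t]\times(b-t,b+2w],\qquad Q_2=(a+t,a+2w]\times(-2w,-t].
$$
Their sides are $2w+t$ and $2w-t$, both in $[w,3w]$, and for large $\ell$ they lie in $[-3\ell,3\ell]^2$. The square $Q_1$ is above and to the left of $Q$, and $Q_2$ is below and to the right of $Q$. Decreasing chains in $Q_1$, $Q$ and $Q_2$ therefore join into one decreasing chain, of length at least
$$
\{2(2w+t)-h\}+\ell+\{2(2w-t)-h\}=\ell'.
$$
All three rectangles lie in $Q(z^\ast;a+4w,b+4w)$, so $T_{\ell'}(z^\ast)\le a+b+8w$. When $U_0<2\ell$, we may take the infimum over $Q$ to get $T_{\ell'}(z^\ast)\le U_0+8w$. This is the stated inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:slow}]
For a fixed word $v$ of length $p$, and fixed $t$ and $x$, the variable $F(v,t,x)-x$ is a sum of $p\le b$ independent standard exponential variables. Since $-\theta-\log(1-\theta)\le\theta^2$ for $0\le\theta\le1/2$, Chernoff's bound with $\theta=u/(2b)$ gives
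$$
\PP(F(v,t,x)-x>p+u)\le e^{-\theta u+b\theta^2}=e^{-(\log k)^2/4}.
$$
By a union bound over the $2k+1$ grid points, a given shift is slow for a given word with probability at most $k^{-4}$ when $k$ is large.

Whether $t$ is slow for $v$ depends only on the strips $v_1+t,\ldots,v_p+t$. Two shifts use disjoint sets of strips unless their difference is one of the at most $b^2$ numbers $v_i-v_j$, which include zero. If $v$ has at least $b^3$ slow shifts, we can therefore select greedily $b$ slow shifts that use pairwise disjoint sets of strips. For any fixed $b$ shifts with this disjointness property, the events of being slow are independent. There are at most $bk^b$ words, and at most $S^b\le k^b$ choices of the shifts. Hence (a) fails with probability at most
$$
bk^b\cdot k^b\cdot k^{-4b}\to0.
$$

For (b), a given strip has no point with first coordinate in $(x,x+3\log k]$ with probability $k^{-3}$. The probability that this happens for one of the $k+S$ strips and some integer $x\in[0,2k]$ is $O(1/k)$. Outside this event, rounding a real $x$ up to an integer gives (b), because $1+3\log k\le4\log k$.
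\end{proof}

\section*{Acknowledgment}
Extending a chain by short pieces whose fluctuations are negligible, as in Lemma~\ref{lm:proj}, is the mechanism of slow decorrelation in random growth. That idea is due to Ferrari \cite{ferrari} and to Corwin, Ferrari and P\'ech\'e \cite{cfp}.

\end{document}
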